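\documentclass[12pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}
\def\DD{\mathcal{D}}\def\UU{\mathcal{U}}\def\PP{\mathcal{P}}\def\MM{\mathcal{M}}
\def\HH{\mathsf{H}}\def\bb{b^{(2)}}\def\co{\colon}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\thk}{th}

\begin{document}

\title{Splittings of locally indicable groups and polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely presented, virtually locally indicable group with $\bb_1(G)=0$. We show that every epimorphism $\phi\co G\to\Z$ is dual to an HNN splitting whose edge group is finitely generated and has the same first $L^2$-Betti number as $\ker\phi$. Hence the minimal $L^2$-complexity of a splitting is the thickness of a polytope. This extends theorems of Friedl--Tillmann and Henneke--Kielak on two-generator one-relator groups, and of Jaikin-Zapirain, Kudlinska and S\'anchez-Peralta on virtually free-by-cyclic groups. The main step is that $L^2$-compressed subgroups of virtually locally indicable groups are $L^2$-independent. The method also shows that compact aspherical $2$-complexes with non-positive immersions have vanishing second $L^2$-Betti number.
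\end{abstract}
\maketitle

\section{Summary of results}

Let $\phi\co G\to\Z$ be an epimorphism. A \emph{splitting of $(G,\phi)$ over $B$} is an HNN decomposition
\[ G=\langle A,t\mid tbt^{-1}=\mu(b),\ b\in B\rangle \]
in which $A$ and $B\le A$ are finitely generated, $\phi(A)=0$ and $\phi(t)=1$. Splittings exist if $G$ is finitely presented, or just of type $\mathrm{FP}_2(\Q)$ \cite{BS78}. Letting $B$ range over their edge groups, we put
\[ c(G,\phi)=\min \rank(B),\qquad c^{(2)}(G,\phi)=\inf \bb_1(B).\]
Recall that $\bb_1(B)=\rank(B)-1$ if $B$ is free and non-trivial. The \emph{thickness} of a polytope $\PP\subset H_1(G;\R)$ is $\thk(\PP,\phi)=\max_\PP\phi-\min_\PP\phi$.

Friedl and Tillmann \cite{FT15} attach a polytope with marked vertices to a two-generator one-relator presentation of a group $G$ with $b_1(G)=2$. They show that the marked vertices determine the Bieri--Neumann--Strebel invariant $\Sigma(G)$. They also show that the thickness equals $c(G,\phi)-1$, provided that $G$ is residually torsion-free elementary amenable. Henneke and Kielak \cite{HK20} weakened this proviso to torsion-freeness.

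Question~9.4 of \cite{FT15} asks for such a polytope for all finitely presented groups, or at least for those of deficiency one. We will see in Section~\ref{sec:example} that $c(G,\phi)-1$ need not be the thickness of any polytope, even in deficiency one. The appropriate quantity is $c^{(2)}(G,\phi)$, compare \cite[Section~5.1]{FLT19}. Jaikin-Zapirain, Kudlinska and S\'anchez-Peralta \cite[Problem~1]{JKS26} ask whether it equals $\bb_1(\ker\phi)$ whenever $\bb_1(G)=0$. They prove this for torsion-free virtually (finitely generated free)-by-cyclic groups and for admissible $3$-manifold groups. A variant for graphs of free abelian groups, extending work of Kudlinska, is due to Olmez \cite{Ol26}.

A group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $G$ be a virtually locally indicable group of type $\mathrm{FP}_2(\Q)$ with $\bb_1(G)=0$. There is a polytope $\PP\subset H_1(G;\R)$ such that for every epimorphism $\phi\co G\to\Z$ we have
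\[ c^{(2)}(G,\phi)=\bb_1(\ker\phi)=\thk(\PP,\phi),\]
and the infimum defining $c^{(2)}(G,\phi)$ is attained.
\end{theorem}

The second equality follows from \cite[Theorem~1.1]{JKS26}; our contribution is the first. We make no assumption on dimension, coherence, residual finiteness or torsion. Virtually locally indicable groups include all virtually free-by-cyclic groups, virtually special groups, torsion-free one-relator groups, ascending HNN extensions of free groups and braid groups. The condition $\bb_1(G)=0$ is necessary, because otherwise $\bb_1(\ker\phi)=\infty$ \cite{Ga02}.

Theorem~\ref{thm:main} rests on a statement about subgroups. Let $K$ be finitely generated and let $\UU(K)$ be its algebra of affiliated operators. A finitely generated subgroup $B\le K$ is \emph{$L^2$-independent} if the kernel of $H_1(B;\UU(K))\to H_1(K;\UU(K))$ has dimension zero. It is \emph{$L^2$-compressed} if $\bb_1(B)\le\bb_1(B')$ for all finitely generated $B'$ with $B\le B'\le K$.

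\begin{theorem}\label{thm:hull}
Let $K$ be a finitely generated, virtually locally indicable group and let $B\le K$ be finitely generated. There is a finitely generated subgroup $B'$ with $B\le B'\le K$ such that in
\[ H_1(B;\UU(K))\to H_1(B';\UU(K))\to H_1(K;\UU(K))\]
the first map is surjective and the second is injective. In particular, $B$ is $L^2$-compressed if and only if it is $L^2$-independent.
\end{theorem}

The last assertion solves \cite[Problem~2]{JKS26} for virtually locally indicable groups. It was proved for free groups by Jaikin-Zapirain \cite{Ja24}, and for torsion-free virtually free-by-cyclic groups in \cite[Theorem~1.4]{JKS26}. Our proof uses neither result.

In deficiency one, Theorem~\ref{thm:main} combines with work of Kielak \cite{Ki20} to give both properties of the Friedl--Tillmann polytope.

\begin{corollary}\label{cor:marked}
Let $G\not\cong\Z$ be a locally indicable group with $\bb_1(G)=0$ which has a finite presentation of deficiency one. There is a polytope $\MM\subset H_1(G;\R)$ with marked vertices such that:
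\begin{enumerate}
\item a non-zero $\phi\in H^1(G;\R)$ represents an element of $\Sigma(G)$ if and only if it attains its maximum on $\MM$ at a single point, which is a marked vertex;
\item $c^{(2)}(G,\phi)=\thk(\MM,\phi)$ for every epimorphism $\phi\co G\to\Z$.
\end{enumerate}
\end{corollary}

Our last result provides a combinatorial condition under which the corollary applies. A $2$-complex $X$ has \emph{non-positive immersions} if every compact connected $Y$ which immerses combinatorially in $X$ satisfies $\chi(Y)\le0$ or $\pi_1(Y)=1$. Presentation complexes of torsion-free one-relator groups are examples \cite{HW16,LW17}.

\begin{theorem}\label{thm:npi}
\begin{enumerate}
\item A locally indicable group $G$ with $\bb_2(G)>0$ has a finitely generated subgroup $B$ with $\bb_1(B)=0$ and $\bb_2(B)>0$.
\item If $X$ is a compact aspherical $2$-complex with non-positive immersions, then $\bb_2(\pi_1(X))=0$.
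\end{enumerate}
\end{theorem}

Part (2) is one implication in a question of Gromov and Wise, see \cite[Question~2]{JL25}; for related work on RFRS groups see \cite{FLS26}. The group $\pi_1(X)$ in (2) is locally indicable \cite{Wi22}. So Corollary~\ref{cor:marked} applies to it whenever $\chi(X)=0$ and $\pi_1(X)\not\cong\Z$.

All the theorems come from one statement, Theorem~\ref{thm:good}, about $1$-cocycles with values in the Linnell skew field. We prove it by two nested inductions, each modelled on earlier work. The outer induction is on the complexity of rational expressions, as in Hughes \cite{Hu70} and Dicks--Herbera--S\'anchez \cite{DHS04}. The inner one is a tower argument in the style of Papakyriakopoulos and Howie \cite{Ho81}, applied to the support of the cocycle. The passage from Theorem~\ref{thm:hull} to Theorem~\ref{thm:main} is the reduction of \cite[Theorem~1.3]{JKS26}, which we reprove so as to allow torsion.

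Section~\ref{sec:field} collects the facts on skew fields. In Section~\ref{sec:good} we define good cocycles and establish their permanence properties, and in Section~\ref{sec:tower} we show that all cocycles are good. Theorem~\ref{thm:hull} is proved in Section~\ref{sec:hull}, and Theorem~\ref{thm:main} and its corollary in Section~\ref{sec:main}. Section~\ref{sec:example} contains the example and Section~\ref{sec:npi} the proof of Theorem~\ref{thm:npi}. Section~\ref{sec:questions} says what remains open.

\subsection*{Convention}
Groups are countable and act on the left. Modules are left modules, except for coefficients in homology. A \emph{$G$-graph} is an oriented graph with a free $G$-action. It is \emph{cofinite} if it has finitely many orbits of vertices and edges. The vertex set of a graph $\Gamma$ is $\Gamma^0$.

\section{The Linnell skew field}\label{sec:field}

\subsection{Basic properties}
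In Sections~\ref{sec:field}--\ref{sec:tower} we fix a locally indicable group $\Omega$, and all groups are subgroups of $\Omega$. For $G\le\Omega$ let $\DD(G)$ be the division closure of $\Q G$ in $\UU(\Omega)$. This is a skew field by Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JLA20}. We write $D=\DD(\Omega)$. The following facts are standard, see \cite[Chapter~10]{Lu02}.

\begin{enumerate}
\item[(D1)] We have $\bb_n(G)=\dim_DH_n(G;D)$. Automorphisms of $\Omega$ extend to $D$.
\item[(D2)] The sum $\sum_{\gamma\in\Omega/G}\gamma\DD(G)$ is direct.
\item[(D3)] Let $\phi\co L\to\Z$ be an epimorphism with kernel $N$, and let $\phi(t)=1$. Then $\DD(L)$ is the Ore field of fractions of the skew Laurent polynomial ring $\Lambda=\DD(N)[t^{\pm1}]=\DD(N)\otimes_{\Q N}\Q L$. In particular $D$ is flat over $\Lambda$, and $\DD(L)$ embeds in the skew field $\DD(N)(\!(t)\!)$ of Laurent series.
\end{enumerate}

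By (D3), each $d\in\DD(L)$ is a series $\sum_nd_n$ with $d_n\in\DD(N)t^n$ and $d_n=0$ for $n\ll0$. We call the $d_n$ the \emph{$\phi$-components} of $d$.

\subsection{Complexity}
The next lemma is a version of the complexity theory of \cite{Hu70,DHS04}. We include a proof of the form that we need. Let $\oplus$ denote the natural (Hessenberg) sum of ordinals. It is commutative and strictly increasing in each variable, and the ordinals below $\omega^\beta$ are closed under it.

\begin{lemma}\label{lem:complexity}
There is a function $\tau$ from $D$ to the ordinals with the following properties.
\begin{enumerate}
\item $\tau(gdh)=\tau(d)$ for $g,h\in\Omega$ and $d\in D$.
\item Every non-zero $d\in D$ can be written as $d=gu$, with $g\in\Omega$ and $u\in\DD(H)$ for a finitely generated subgroup $H$, so that the following holds. If $H\le L$ and $\phi\co L\to\Z$ is an epimorphism with $\phi(H)\ne0$, then all $\phi$-components of $u$ satisfy $\tau(u_n)<\tau(u)$.
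\end{enumerate}
\end{lemma}

We call $H$ a \emph{source} of $u$. This notion is compatible with conjugation by $\Omega$.

\begin{proof}
We define expressions and their values in $D$ recursively. An \emph{expression} is a formal sum $E=m_1+\dots+m_r$, $r\ge0$, of \emph{monomials}
\[ m=q\,g\,E_1^{-1}\cdots E_k^{-1},\qquad k\geq 0,\]
where $q\in\Q$, $g\in\Omega$, and the $E_i$ are expressions with non-zero value. Put
\[ \lambda(m)=\omega^{\tau(E_1)}\oplus\dots\oplus\omega^{\tau(E_k)},\qquad \tau(E)=\omega^{\lambda(m_1)}\oplus\dots\oplus\omega^{\lambda(m_r)}.\]
Conjugating all group elements in an expression conjugates its value and does not change $\tau$. So group elements can be moved past inverses at no cost. In particular, a product of monomials $m,m'$ can be rewritten as a monomial with $\lambda=\lambda(m)\oplus\lambda(m')$. The values of expressions therefore form a skew field containing $\Q\Omega$, which must be $D$. Let $\tau(d)$ be the least $\tau(E)$ over all expressions $E$ with value $d$. Then (1) holds, and $\tau(d+d')\le\tau(d)\oplus\tau(d')$.

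Call a non-empty expression \emph{reduced} if its first monomial has $g=1$ and all expressions inverted in it are reduced. Moving group elements to the left, we can rewrite any non-empty expression as $gE$ with $E$ reduced, without changing $\tau$. Let $H(E)$ be generated by all group elements which occur in $E$, at any depth. Then (2) follows by applying the next claim to a minimal expression.

\begin{claim}
Let $E$ be reduced, and let $\phi\co L\to\Z$ be an epimorphism with $H(E)\le L$ and $\phi(H(E))\ne0$. Then each $\phi$-component $e_n$ of the value of $E$ has $\tau(e_n)<\tau(E)$.
\end{claim}

We use induction on the depth of $E$. Consider a monomial $m=qgE_1^{-1}\cdots E_k^{-1}$ of $E$. If $\phi(H(E_i))=0$, then $E_i^{-1}$ is homogeneous of degree $0$.

Suppose that $\phi(H(E_i))\neq0$, and let $\sum_{n\ge s}v_n$ be the value of $E_i$, with $v_s\neq0$. By the geometric series, each component of $E_i^{-1}$ is a finite signed sum of products of factors $v_s^{-1}$ and $v_n$. By induction $\tau(v_n)<\tau(E_i)$. Hence $v_s^{-1}$ is a monomial with $\lambda<\omega^{\tau(E_i)}$. Also, $v_n$ is a sum of monomials $m'$ with
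\[ \lambda(m')\le\omega^{\lambda(m')}\le\tau(v_n)<\omega^{\tau(E_i)}.\]
So each component of $E_i^{-1}$ is a finite sum of monomials with $\lambda<\omega^{\tau(E_i)}$.

It follows that there are two kinds of monomials $m$ in $E$. If $\phi$ vanishes on every $H(E_i)$, then $m$ is homogeneous of degree $\phi(g)$. Otherwise each component of $m$ is a finite sum of monomials with $\lambda<\lambda(m)$, and so has $\tau<\omega^{\lambda(m)}$. If a monomial of the second kind occurs, the claim follows by summing. If not, then $m_1$ has degree $0$ and some other monomial has non-zero degree. Each $e_n$ is then the value of a proper subsum of $E$, and again the claim follows.
\end{proof}

\section{Good cocycles}\label{sec:good}

\subsection{Relations}
We need to treat several subgroups at once, and equivalence relations are a convenient way to do so. Let $Y$ be a free $G$-set. A \emph{relation}, or $G$-relation, on $Y$ is a $G$-invariant equivalence relation. It is \emph{finitely generated} if it is generated by finitely many orbits of pairs. For $Y=G$, the relations are the partitions into the left cosets of a subgroup.

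Let $I(R)\subset\Q[Y]$ be spanned by the differences $y-x$ with $(x,y)\in R$, and put
\[ \HH(R)=\HH_G(R)=D\otimes_{\Q G}I(R).\]
The module $I(R)$ determines $R$, and $R$ is finitely generated if and only if $I(R)$ is. In that case $\HH(R)$ is finite-dimensional. The join of two relations satisfies $I(R\vee S)=I(R)+I(S)$, and $\HH$ turns directed unions into direct limits. As $\Q[Y]$ is free, there is a natural exact sequence
\begin{equation}\label{eq:tor}
0\to\Tor_1^{\Q G}(D,\Q[Y/R])\to\HH(R)\to D\otimes_{\Q G}\Q[Y].
\end{equation}
We say that $S\subset R$ is \emph{independent in $R$} if $\HH(S)\to\HH(R)$ is injective.

Let $G'\le G$, and let $Y'\subset Y$ be a $G'$-invariant subset whose translates $\gamma Y'$, $\gamma\in G/G'$, are disjoint. A $G'$-relation $R'$ on $Y'$ generates a $G$-relation $R$ on $Y$, which we call \emph{induced}. We have $\HH_G(R)=\HH_{G'}(R')$, and the subrelations of $R$ are those induced from subrelations of $R'$.

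\subsection{Cocycles}
For a set $X$ we write $I(X)\subset\Q[X]$ for the span of all differences. A \emph{cocycle for $G$} is a pair $(X,f)$, where $X$ is a non-empty free $G$-set and $f\co I(X)\to D$ is $\Q G$-linear. We write $f(x,y)=f(y-x)$. Given a $G$-map $p\co Y\to X$ and a relation $R$ on $Y$, we abbreviate $f(px,py)$ to $f(x,y)$ and put
\[ R^f=\{(x,y)\in R\mid f(x,y)=0\}.\]
A subgroup $P\le G$ is \emph{$f$-elliptic} if for some, equivalently every, $x\in X$ there is a $u\in D$ with $f(x,gx)=(g-1)u$ for all $g\in P$.

The cocycle $(X,f)$ is \emph{good for $G$} if it satisfies two conditions.
\begin{enumerate}
\item[(G1)] Let $Y\to X$ be a map of free $G$-sets and let $R$ be a finitely generated relation on $Y$. Then every finitely generated $S\subset R^f$ is contained in a finitely generated $S'\subset R^f$ which is independent in $R$.
\item[(G2)] For every $A\le G$, the space $H_2(A;D)$ is spanned by the images of $H_2(P;D)$, where $P$ runs over the $f$-elliptic subgroups of $A$.
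\end{enumerate}
Condition (G2) is needed only for Theorem~\ref{thm:npi}. By passing to direct limits, (G1) implies that $R^f$ is independent in $R$ for \emph{every} relation $R$ on $Y$.

The zero cocycle is good, and so is every cocycle for the trivial group. Goodness is unaffected by conjugating all the data by an element of $\Omega$, and by multiplying $f$ on the right by an element of $\Omega$. It passes to invariant subsets of $X$. It also passes to subgroups of $G$, as one sees by inducing.

\begin{lemma}\label{lem:local}
Let $(X,f)$ be a cocycle for $G$. Suppose that for all finite subsets $G_0\subset G$ and $X_0\subset X$ there are a subgroup $G'\le G$ containing $G_0$ and a $G'$-invariant subset $X'\subset X$ containing $X_0$ such that $(X',f)$ is good for $G'$. Then $(X,f)$ is good for $G$.
\end{lemma}

\begin{proof}
A finitely generated relation $R$ is generated by finitely many pairs $(y_i,gy_j)$, where $y_1,\dots,y_k$ lie in distinct orbits. Choose $G'$ containing these elements $g$, and $X'$ containing the images of the $y_i$. Then $R$ is induced from a finitely generated $G'$-relation on $\bigcup_iG'y_i$, which gives (G1). Condition (G2) holds because homology commutes with directed unions.
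\end{proof}

\begin{lemma}\label{lem:sum}
Let $(X,f)$ and $(X,f_n)$ be cocycles for $G$, and assume one of the following.
\begin{enumerate}
\item[(a)] The cocycle $f$ is the finite sum of the $f_n$, and the $f_n$ take values in submodules of $D$ whose sum is direct.
\item[(b)] There is an epimorphism $\phi\co L\to\Z$ with $G\le\ker\phi$ such that $f$ takes values in $\DD(L)$ and the $f_n$ are its $\phi$-components.
\end{enumerate}
If every $f_n$ is good, then so is $f$.
\end{lemma}

\begin{proof}
In both cases $R^f=\bigcap_nR^{f_n}$. If $R$ is finitely generated, then $\Hom_{\Q G}(I(R),D)$ is a finite-dimensional right $D$-vector space. So finitely many of the $f_n$ span all the others on $I(R)$, and the intersection can be taken over these. We apply (G1) to them one after another, each time replacing $R$ by the relation $S'$ just obtained. This gives (G1) for $f$.

For (G2) we may assume that $A$ is finitely generated. In the same way, $H_2(A;D)$ is spanned by classes coming from subgroups $P$ which are $f_n$-elliptic for all $n$. In case (a) such a $P$ is clearly $f$-elliptic. In case (b) we may assume $P\ne1$. Pick $1\neq h\in P$ and put $u=(h-1)^{-1}f(x,hx)$. Its components are $u_n=(h-1)^{-1}f_n(x,hx)$, so $f_n(x,gx)=(g-1)u_n$ for all $g\in P$. Thus $f(x,gx)=(g-1)u$.
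\end{proof}

\subsection{Extensions by $\Z$}

\begin{lemma}\label{lem:cyclic}
Let $\phi\co G\to\Z$ be an epimorphism with kernel $N$, and let $(X,f)$ be a cocycle for $G$. If it is good for $N$, then it is good for $G$.
\end{lemma}

\begin{proof}
Let $A\le G$ with $\phi(A)\neq0$. By Shapiro's lemma and (D3) applied to $A$,
\[ H_2(A;D)=D\otimes_\Lambda H_2(A\cap N;\DD(A\cap N)).\]
So $H_2(A;D)$ is spanned by the image of $H_2(A\cap N;D)$, and (G2) follows.

Now let $S\subset R^f\subset R$ be as in (G1), and let $\phi(t)=1$.

\begin{claim}
The map $\HH_G(R^f)\to\HH_G(R)$ is injective.
\end{claim}

We know that $\HH_N(R^f)\to\HH_N(R)$ is injective. Since $D$ is free over $\DD(N)$, the inclusion $I(R^f)\subset I(R)$ stays injective under $\DD(N)\otimes_{\Q N}-$. This functor equals $\Lambda\otimes_{\Q G}-$, and $D$ is flat over $\Lambda$. The claim follows.

It remains to find a finitely generated $S'$ with $S\subset S'\subset R^f$ which is independent in $R^f$. Fix a finite set $\Pi$ of pairs generating $R$. Let $R_m$ be the $N$-relation generated by $\Pi,t\Pi,\dots,t^m\Pi$, and put
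\[ E_m=\HH_N(R_m),\qquad W_m=\HH_N(R_m^f).\]
As $f$ is good for $N$, we have $W_m\subset E_m$. Let $\xi\co E_m\to E_{m+1}$ be induced by inclusion, and define $\eta\co E_m\to E_{m+1}$ by $\eta(d\otimes z)=dt^{-1}\otimes tz$. These maps are $D$-linear and commute. They make $E=\bigoplus_mE_m$ a graded module over the Noetherian ring $D[\xi,\eta]$, generated by the finite-dimensional space $E_0$. Hence the submodule $W=\bigoplus_mW_m$ is finitely generated. So $\overline W=W/(\xi-\eta)W$ is a finitely generated graded $D[\xi]$-module, and $\xi\co\overline W_m\to\overline W_{m+1}$ is bijective for large $m$.

\begin{claim}
For large $m$ the natural map $\overline W_m\to\HH_G(R^f)$ is an isomorphism.
\end{claim}

Put $R_\infty=\bigcup_m R_m$ and $W_\infty=\HH_N(R_\infty^f)$. The direct limit of the $\overline W_m$ is $W_\infty/(1-\eta)W_\infty$. Since $R^f=\bigcup_kt^{-k}R_\infty^f$, the space $\HH_N(R^f)$ is the direct limit of $W_\infty\xrightarrow{\eta}W_\infty\xrightarrow{\eta}\cdots$. So $W_\infty$ and $\HH_N(R^f)$ have the same $\eta$-coinvariants. The coinvariants of the latter are $\HH_G(R^f)$, which proves the claim.

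Take $m$ so large that the claim applies and $R_m^f$ contains translates of finitely many pairs generating $S$. Choose a finitely generated $N$-relation $F\subset R_m^f$ which contains these translates and for which $\HH_N(F)\to W_m$ is onto. By (G1) for $N$, there is a finitely generated $N$-relation $F'$ with
\[ F\cup tF\subset F'\subset R_{m+1}^f\quad\text{and}\quad \HH_N(F')\xrightarrow{\ \cong\ }W_{m+1}.\]
Let $S'$ be the $G$-relation generated by $F'$. Then $S\subset S'\subset R^f$. The surjection $W_{m+1}\cong\HH_N(F')\to\HH_G(S')$ kills $(\xi-\eta)W_m$, because $F\cup tF\subset F'$. We obtain maps
\[ \overline W_{m+1}\twoheadrightarrow\HH_G(S')\to\HH_G(R^f)\]
whose composite is an isomorphism. Hence the second map is injective.
\end{proof}

\subsection{Excision}
If $f$ is a cocycle on the vertices of a graph and $e$ is an edge from $x$ to $y$, we write $f(e)=f(x,y)$.

\begin{lemma}\label{lem:excision}
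Let $\Gamma$ be a connected $G$-graph and let $(\Gamma^0,f)$ be a cocycle for $G$. Let $Z\subset\Gamma$ be a connected subgraph with stabilizer $G_1$, and let $W\subset D$ be a $\Q G_1$-submodule. Suppose that:
\begin{enumerate}
\item the translates $\gamma Z$, $\gamma\in G/G_1$, are disjoint, and the sum $\sum_{\gamma\in G/G_1}\gamma W$ is direct;
\item $f(e)\in W$ for all edges of $Z$, and $f(e)=0$ for all edges not in $GZ$.
\end{enumerate}
If $(Z^0,f)$ is good for $G_1$, then $(\Gamma^0,f)$ is good for $G$.
\end{lemma}

\begin{proof}
We may assume that $G\neq1$. Let $f^\gamma$ be the $\gamma W$-component of $f$. It vanishes on all edges outside $\gamma Z$. Since $\gamma Z$ is connected, $f(x,y)=f^\gamma(x,y)$ for $x,y\in\gamma Z^0$.

Let $V$ be the quotient of $\Gamma^0$ by the relation $f(x,y)=0$, and let $V_1$ be the image of $Z^0$. Then
\begin{equation}\label{eq:direct}
I(V)=\bigoplus_{\gamma\in G/G_1}I(\gamma V_1).
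\end{equation}
Indeed, the summands span because $\Gamma$ is connected. For $x\in V$ there is exactly one point $\rho_\gamma(x)\in\gamma V_1$ with $f^\gamma(x,\rho_\gamma(x))=0$; to find it, follow a path until it first meets $\gamma Z$. The map $\rho_\gamma$ is the identity on $\gamma V_1$ and is constant on every other translate of $V_1$. So the sum is direct.

\smallskip\noindent\emph{Proof of (G2).}
For $A\le G$ consider the exact sequence
\[ \bigoplus_{v\in A\backslash V}H_2(A_v;D)\to H_2(A;D)\to\Tor_1^{\Q A}(D,I(V)).\]
The stabilizers $A_v$ are $f$-elliptic. By \eqref{eq:direct}, the last term is the direct sum over $\gamma\in A\backslash G/G_1$ of the spaces $\Tor_1^{\Q A_\gamma}(D,I(\gamma V_1))$, where $A_\gamma=A\cap\gamma G_1\gamma^{-1}$. The cocycle $(\gamma Z^0,f)$ is good for $A_\gamma$. Applying (G1) and \eqref{eq:tor} to the relation with a single class, we see that $\Tor_1^{\Q A_\gamma}(D,\Q[\gamma V_1])\to H_1(A_\gamma;D)$ is injective. Hence $H_2(A_\gamma;D)$ maps onto the summand indexed by $\gamma$. So $H_2(A;D)$ is spanned by classes from the $A_v$ and the $A_\gamma$, and (G2) for the $A_\gamma$ completes the argument.

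\smallskip\noindent\emph{Proof of (G1).}
Let $p\co Y\to\Gamma^0$ and $S\subset R^f\subset R$ be as in (G1). For each of finitely many pairs $(x,y)$ generating $R$, choose a path of positive length in $\Gamma$ from $px$ to $py$, and attach to $Y$ a free orbit of copies of this path. We get a locally finite $G$-graph $\Delta$ with finitely many orbits of edges, and $p$ extends to a graph map $\Delta\to\Gamma$. The relation $R^+$ on $\Delta^0$ generated by the edges restricts to $R$ on $Y$.

It suffices to prove (G1) for $R^+$. To see this, let $S^+\subset R^+$ be finitely generated and independent. Choose an equivariant retraction $\Q[\Delta^0]\to\Q[Y]$ which sends each vertex to an $S^+$-equivalent point of $Y$, or to $0$ if there is none. It retracts $I(S^+)$ onto $I(S^+|_Y)$. So $S^+|_Y$ is finitely generated and independent in $S^+$, hence in $R^+$, hence in $R$. From now on we assume that $Y=\Delta^0$ and $R=R^+$.

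Put $R^0=R^f$. Let $R^1$ be generated by the pairs in $R$ whose two members lie over a common translate of $Z$, and put $R^{01}=R^0\cap R^1$. Every edge of $\Delta$ belongs to $R^0$ or $R^1$, so $I(R)=I(R^0)+I(R^1)$. Applying \eqref{eq:direct} to each $R$-class gives $I(R^0)\cap I(R^1)=I(R^{01})$. Thus $\HH(R)$ is the pushout of $\HH(R^0)\leftarrow\HH(R^{01})\to\HH(R^1)$.

For $\ell\ge1$ and $*\in\{0,1,01\}$, let $R^*_\ell$ be generated by the pairs of $R^*$ at distance at most $\ell$ in $\Delta$. These relations are finitely generated. Let $Q_\ell$ be the pushout of
\[ \HH(R^0_\ell)\leftarrow\HH(R^{01}_\ell)\to\HH(R^1_\ell).\]
The direct limit of the $Q_\ell$ is $\HH(R)$.

\begin{claim}
The space $Q_\ell$ is spanned by the classes of the edges of $\Delta$.
\end{claim}

Let $(x,y)$ be a pair in $R^0$ or $R^1$, joined by a geodesic $x=x_0,\dots,x_d=y$ with $2\le d\le\ell$. If the pair lies in both relations, then its two classes in $Q_\ell$ agree. So it suffices to split it into two shorter pairs, within one of the two relations that contains it. There are four cases.
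\begin{enumerate}
\item[(i)] If $(x,y)\in R^0$ and $f(x,x_1)=0$, we split at $x_1$ in $R^0$.
\item[(ii)] If $x$, $y$ and some intermediate $x_i$ lie over $\gamma Z$, we split at $x_i$ in $R^1$.
\item[(iii)] Suppose that $x$ and $y$ lie over $\gamma Z$, but no intermediate vertex does. Then $f(x,y)=f^\gamma(x,y)=0$, and the first edge does not lie over $GZ$. So (i) applies.
\item[(iv)] Suppose that $(x,y)\in R^0$ and $f(x,x_1)\neq0$. The first edge lies over some $\gamma Z$. Let $x_i$ be the last vertex over $\gamma Z$. Then $f(x,x_i)=f^\gamma(x,x_i)=f^\gamma(x,y)=0$. If $i<d$ we split at $x_i$ in $R^0$, and if $i=d$ then (ii) applies.
\end{enumerate}
This proves the claim.

By the claim, the maps $Q_\ell\to Q_{\ell+1}$ are surjections of finite-dimensional spaces. So we can fix $\ell$ such that $Q_\ell\to\HH(R)$ is an isomorphism and $S\subset R^0_\ell$. The relation $R^1_\ell$ is induced from a finitely generated $G_1$-relation on $p^{-1}(Z^0)$. By hypothesis there is a finitely generated $F$ with $R^{01}_\ell\subset F\subset(R^1_\ell)^f$ which is independent in $R^1_\ell$. Put $S'=R^0_\ell\vee F$. The pushout of $\HH(R^0_\ell)\leftarrow\HH(R^{01}_\ell)\to\HH(F)$ injects into $Q_\ell\cong\HH(R)$ and surjects onto $\HH(S')$. Hence $S'$ is independent in $R$, and $S\subset S'\subset R^f$.
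\end{proof}

\section{The tower argument}\label{sec:tower}

\begin{theorem}\label{thm:good}
Every cocycle for a subgroup $G$ of $\Omega$ is good.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:local} we may assume that $G$ is finitely generated and that the cocycle is $(\Gamma^0,f)$, where $\Gamma$ is a connected cofinite $G$-graph. Let $e_1,\dots,e_r$ represent the orbits of edges on which $f$ is non-zero. We argue by induction, over all such triples $(G,\Gamma,f)$, on the ordinal
\[ \kappa(\Gamma,f)=\omega^{\tau(f(e_1))}\oplus\dots\oplus\omega^{\tau(f(e_r))}.\]
If $r=0$, then $f=0$ is good. So assume that $r\geq1$.

\smallskip\noindent\emph{Step 1: normalizing the values.}
By Lemma~\ref{lem:complexity} we have $f(e_j)=g_ju_j$, where $g_j\in\Omega$ and $u_j$ has a source $H_j$. Put $H=\langle H_1,\dots,H_r\rangle$. The cocycle $f$ takes values in $\bigoplus_{\gamma\in\Omega/H}\gamma\DD(H)$, which is a direct sum of $\Q G$-modules indexed by $G\backslash\Omega/H$. If the $g_j$ lie in more than one double coset, then the corresponding summands of $f$ all have smaller $\kappa$, and Lemma~\ref{lem:sum}(a) applies.

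So suppose that all $g_j$ lie in $Gg_1H$. After translating the $e_j$ by elements of $G$, we have $g_j\in g_1H$. We replace $f$ by $fg_1^{-1}$, and conjugate the $u_j$ and $H_j$ by $g_1$. We then have
\[ f(e_j)=h_ju_j\in\DD(H),\qquad h_j\in H.\]

\smallskip\noindent\emph{Step 2: the support.}
The sources need not lie in $G$, so we introduce a further subgroup. Let $w_1,\dots,w_k\in\DD(H)$ be a basis of the left $\DD(G\cap H)$-span of the $f(e_j)$. The coordinates of the $f(e_j)$ lie in $\DD(J)$ for some finitely generated $J\le G\cap H$. Put $W=\bigoplus_i\DD(J)w_i$. By (D2) for $J$, the sum of the $\gamma W$ with $\gamma\in(G\cap H)/J$ is direct, and it lies in $\DD(H)$. By (D2) for $H$, the sum $\sum_{\gamma\in G/J}\gamma W$ is therefore direct.

For $J\le A\le G$, let $f_A$ be the projection of $f$ to $\bigoplus_{\gamma\in A/J}\gamma W$. Then $(\Gamma^0,f_A)$ is a cocycle for $A$. It agrees with $f$ on the edges $ae_j$ with $a\in A$, and vanishes on all other edges. In particular $f_G=f$, so it suffices to prove the following.

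\begin{claim}
For every $A$ with $J\le A\le G$, the cocycle $(\Gamma^0,f_A)$ is good for $A$.
\end{claim}

Choose a connected, $J$-invariant, $J$-cofinite subgraph $Z\subset\Gamma$ containing all the $e_j$. Let $\nu(A)$ be the number of $A$-orbits of vertices in $AZ$. Since $\nu(A)\le\nu(J)<\infty$, we can prove the claim by downward induction on $\nu(A)$.

\smallskip\noindent\emph{Step 3: passing to a component.}
Let $Z_1$ be the component of $AZ$ which contains $Z$, and let $A_1\ge J$ be its stabilizer in $A$. Then $Z_1=A_1Z$ and $\nu(A_1)=\nu(A)$. The group $A_1$ acts freely and cofinitely on the connected graph $Z_1$, so it is finitely generated. The cocycles $f_A$ and $f_{A_1}$ have the same restriction $f'$ to $Z_1^0$. We apply Lemma~\ref{lem:excision} to $Z_1$ and the module $\bigoplus_{\gamma\in A_1/J}\gamma W$. It shows that we need only prove that $(Z_1^0,f')$ is good for $A_1$.

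This is clear if $A_1=1$. Otherwise $L=\langle A_1,H\rangle$ is finitely generated and non-trivial, so local indicability provides an epimorphism $\phi\co L\to\Z$. Put $N=A_1\cap\ker\phi$. The values of $f'$ lie in $\DD(L)$, and its $\phi$-components $f'_n$ are cocycles for $N$. We will show that each $f'_n$ is good for $N$. Lemma~\ref{lem:sum}(b) then shows that $f'$ is good for $N$. If $N\ne A_1$, Lemma~\ref{lem:cyclic} shows that it is good for $A_1$.

\smallskip\noindent\emph{Step 4: the case $\phi(H)=0$.}
Here $J\le N$, and there is a $t\in A_1$ with $\phi(t)=1$. The map $N\backslash NZ^0\to A_1\backslash Z_1^0$ is onto. If it were injective, then by freeness of the action the graphs $t^nNZ$, $n\in\Z$, would be pairwise disjoint. This is impossible, as their union $Z_1$ is connected. Hence $\nu(N)>\nu(A)$, and $f_N$ is good for $N$ by the inner induction. Each $f(e_j)$ is homogeneous of degree $0$, so
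\[ f'_n(x,y)=t^nf_N(t^{-n}x,t^{-n}y).\]
Thus every $f'_n$ is good for $N$.

\smallskip\noindent\emph{Step 5: the case $\phi(H)\neq0$.}
Let $\Gamma'\subset Z_1$ be a component of the preimage of a finite connected subgraph of $N\backslash Z_1$, and let $N'$ be its stabilizer in $N$. Any finite subsets of $N$ and of $Z_1^0$ are contained in some such $N'$ and $\Gamma'$. By Lemma~\ref{lem:local} and the outer induction, it suffices to show that $\kappa(\Gamma',f'_n)<\kappa(\Gamma,f)$.

Distinct $N'$-orbits of edges of $\Gamma'$ lie in distinct $N$-orbits. The cocycle $f'_n$ vanishes except on the edges $ae_j$ with $a\in A_1$, where
\[ f'_n(ae_j)=ah_j\,(u_j)_{n-\phi(ah_j)}.\]
If $\phi(H_j)=0$, this is non-zero only when $\phi(ah_j)=n$, and so on at most one $N$-orbit. The total contribution of $j$ to $\kappa(\Gamma',f'_n)$ is then at most $\omega^{\tau(u_j)}$. If $\phi(H_j)\ne0$, then by Lemma~\ref{lem:complexity} the contribution of $j$ is a finite natural sum of terms $\omega^\beta$ with $\beta<\tau(u_j)$. It is therefore less than $\omega^{\tau(u_j)}$. The second possibility occurs for at least one $j$, so $\kappa(\Gamma',f'_n)<\kappa(\Gamma,f)$.

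This proves the claim, and with it the theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:hull}}\label{sec:hull}

Let $\Omega$ be a locally indicable normal subgroup of finite index in $K$, and let $D=\DD(\Omega)$. We regard $K$ as a free $\Omega$-set. For $A\le K$, let $R_A$ be the partition of $K$ into left cosets of $A$. It is finitely generated as an $\Omega$-relation if and only if $A$ is finitely generated. Every $K$-invariant equivalence relation on $K$ has this form.

Since $\UU(K)=\UU(\Omega)\otimes_{\Q\Omega}\Q K$, we have
\begin{equation}\label{eq:U}
H_1(A;\UU(K))=\UU(\Omega)\otimes_D\Tor_1^{\Q\Omega}(D,\Q[K/A]),
\end{equation}
and the $\Tor$ term has dimension $[K:\Omega]\,\bb_1(A)$ over $D$. In view of \eqref{eq:tor} and \eqref{eq:U}, we need a finitely generated $B'\ge B$ such that $\HH(R_B)\to\HH(R_{B'})$ is surjective and $\HH(R_{B'})\to\HH(R_K)$ is injective.

Let $U$ be the image of $\HH(R_B)$ in the finite-dimensional space $\HH(R_K)$. Choose $D$-linear functionals $f_1,\dots,f_k$ on $\HH(R_K)$ whose common kernel is $U$. Each defines a cocycle $(K,f_i)$ for $\Omega$, which is good by Theorem~\ref{thm:good}. Applying (G1) to these in turn, we get a finitely generated $\Omega$-relation $S\supset R_B$ which is independent in $R_K$ and on which all $f_i$ vanish. So $\HH(S)$ maps isomorphically onto $U$, and $\HH(R_B)\to\HH(S)$ is onto.

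It remains to make $S$ invariant under $K$. Conjugation by $g\in K$ induces an automorphism of $D$, and $gR_B=R_B$. Hence $\HH(R_B)\to\HH(gS)$ is also onto. The join of the finitely many relations $gS$ is $K$-invariant and finitely generated. It therefore equals $R_{B'}$ for a finitely generated subgroup $B'\ge B$. As $I(R_{B'})=\sum_gI(gS)$, the map $\HH(R_B)\to\HH(R_{B'})$ is onto. It factors through $\HH(S)$, which injects into $\HH(R_K)$. It follows that $\HH(S)\cong\HH(R_{B'})$, so $R_{B'}$ is independent in $R_K$. This proves the first assertion.

An $L^2$-independent subgroup is clearly $L^2$-compressed. If $B$ is not $L^2$-independent, then $\bb_1(B')<\bb_1(B)$, so $B$ is not $L^2$-compressed. Note also that by \eqref{eq:U}, for an $L^2$-independent subgroup $B$ the map $H_1(B;\UU(K))\to H_1(K;\UU(K))$ is actually injective. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

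Let $G$ and $\phi$ be as in the theorem. Let $G_0$ be a locally indicable subgroup of finite index $d$, and put $N=\ker\phi$. In the next two subsections homology has coefficients in $\UU(G)$, which is flat over $\UU(A)$ for every $A\le G$.

\subsection{The lower bound}
This bound is known, see \cite{JKS26}. Consider a splitting over $B$ with vertex group $A$. The finite index subgroup $G_n=\phi^{-1}(n\Z)$ is an HNN extension over $B$ of the group $A_n=\langle t^iAt^{-i}\mid0\le i<n\rangle$. Since $\bb_1(G_n)=0$, the Mayer--Vietoris sequence $H_1(B)\to H_1(A_n)\to H_1(G_n)$ gives $\bb_1(A_n)\le\bb_1(B)$. The group $N$ is an increasing union of conjugates of the $A_n$. Hence $\bb_1(N)\le\bb_1(B)$.

\subsection{The upper bound}
The first $L^2$-Betti numbers of finitely generated subgroups of $G$ lie in $\frac1d\Z$. So there is a splitting for which $\bb_1(B)$ is minimal.

\begin{claim}
Both $B$ and $\mu(B)$ are $L^2$-independent in $A$.
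\end{claim}

Suppose that $B$ is not. By Theorem~\ref{thm:hull} there is a finitely generated $B'$ with $B\le B'\le A$ and $\bb_1(B')<\bb_1(B)$. Let $A'$ be the amalgam of $A$ with a copy $B''$ of $B'$, in which $\mu(B)\le A$ is identified with the copy of $B$. A Tietze transformation shows that $G$ is the HNN extension of $A'$ in which $t$ conjugates $B'$ to $B''$. This is a splitting of $(G,\phi)$ over $B'$, contrary to minimality. The argument for $\mu(B)$ is the same, with $t^{-1}$ in place of $t$. This proves the claim.

Now $N$ is the fundamental group of a line of groups, with vertex groups $t^iAt^{-i}$ and edge groups $t^iBt^{-i}$. There is an exact sequence
\[ \bigoplus_{i\in\Z}H_1(t^iBt^{-i})\to\bigoplus_{i\in\Z}H_1(t^iAt^{-i})\to H_1(N).\]
By the claim, each summand on the left injects into both adjacent summands in the middle. So the image of a non-zero element on the left has at least two non-zero coordinates. Thus $H_1(A)\to H_1(N)$ is injective, and $\bb_1(B)\le\bb_1(A)\le\bb_1(N)$. Together with the lower bound, this gives $\bb_1(B)=c^{(2)}(G,\phi)=\bb_1(N)$.

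\subsection{The polytope}
The group $G_0$ is finitely generated and torsion-free, satisfies the strong Atiyah conjecture \cite{JLA20}, and has $\bb_1(G_0)=0$. For such a group, \cite[Theorem~1.1]{JKS26} provides a symmetric polytope $P_0\subset H_1(G_0;\R)$ with $\max_{P_0}\psi=\bb_1(\ker\psi)$ for every epimorphism $\psi\co G_0\to\Z$. Let $\phi(G_0)=a\Z$ with $a>0$. Then $N\cap G_0$ has index $d/a$ in $N$, and so
\[ \bb_1(N)=\tfrac ad\,\bb_1(N\cap G_0)=\tfrac1d\max\nolimits_{P_0}\phi.\]
We take $\PP$ to be the image of $\frac1{2d}P_0$ in $H_1(G;\R)$. This completes the proof of Theorem~\ref{thm:main}. \qed

\subsection{Proof of Corollary~\ref{cor:marked}}
If $\Sigma(G)$ is empty, we take the polytope $\PP$ with no marked vertices. So assume that $\Sigma(G)\neq\emptyset$.

Let $X$ be the $2$-complex of a presentation of deficiency one, and let $D=\DD(G)$. Since $\chi(X)=0$ and $\bb_0(G)=\bb_1(G)=0$, we have $H_2(X;D)=0$. It follows that $X$ is aspherical. It also follows that $\bb_2(\ker\phi)=0$ for every epimorphism $\phi\co G\to\Z$, since $H_2(X;\Lambda)\subset H_2(X;D)$ for $\Lambda$ as in (D3). As $\ker\phi$ is infinite, we get $-\chi^{(2)}(\ker\phi)=\bb_1(\ker\phi)$.

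\begin{claim}
The group $G$ is an ascending HNN extension of a non-trivial finitely generated free group.
\end{claim}

Since $\Sigma(G)$ is open, it contains the class of an epimorphism $\psi\co G\to\Z$. So $G$ is an ascending HNN extension of a finitely generated subgroup $A$ of $N=\ker\psi$ \cite{BNS87}, and $A\ne1$ because $G\not\cong\Z$. By Sikorav's theorem \cite{Si87}, there is a $t$ with $\psi(t)=\pm1$ such that the chain complex of $X$ over the Novikov ring $\Z N(\!(t)\!)$ is exact in degrees $0$ and $1$. Its second homology is then a direct summand of the chain module, and is stably free of rank $\chi(X)=0$. It vanishes, because $\Z N(\!(t)\!)$ embeds in the skew field $\DD(N)(\!(t)\!)$. So the Novikov complex is contractible.

We now argue as in \cite{Fi24}. For a right $\Z N$-module $M$, the induced module $M\otimes_{\Z N}\Z G$ embeds in the $\Z N(\!(t)\!)$-module $M(\!(t)\!)$. As $X$ has dimension two, we get $H_2(N;M)\subset H_2(X;M(\!(t)\!))=0$. Thus $N$ has homological dimension at most one. A group of homological dimension at most one which satisfies the Atiyah conjecture is locally free \cite{KLL09}. Hence $A$ is free, which proves the claim.

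For a group as in the claim, Kielak \cite[Section~5]{Ki20} shows that the vertices of the $L^2$-torsion polytope can be marked so that (1) holds, after reflecting the polytope in the origin if the sign conventions require it. The thickness of this polytope is $-\chi^{(2)}(\ker\phi)$ \cite{FK18}. So (2) follows from Theorem~\ref{thm:main}. \qed

\section{Example}\label{sec:example}

We show that the rank cannot be used in place of $\bb_1$. Consider the right-angled Artin group
\[ G=\langle a,b,s,u\mid[s,a],[a,b],[b,u]\rangle.\]
It is locally indicable, has deficiency one and satisfies $\bb_1(G)=0$. Let $\alpha,\beta\co G\to\Z$ be the members of the dual basis corresponding to $s$ and $u$. Then $(G,\alpha)$ splits over $\langle a\rangle$ and $(G,\beta)$ splits over $\langle b\rangle$. So $c(G,\alpha)\le1$ and $c(G,\beta)\le1$.

Now take any splitting of $(G,\phi)$, where $\phi=\alpha+\beta$, and let $B$ be its edge group. All elements which fix a point of the Bass--Serre tree lie in $\ker\phi$, so $s$ is hyperbolic. The element $a$ commutes with $s$, and hence translates along the axis of $s$. Some $a^ms^n$ with $m\neq0$ therefore fixes the axis, and applying $\phi$ gives $n=0$. So $a$ fixes the axis, and is conjugate into $B$. Using $u$, we see likewise that $b$ is conjugate into $B$. Since $a$ and $b$ are linearly independent in $H_1(G;\Z)$, the group $B$ is not cyclic. Thus $c(G,\alpha+\beta)\geq2$.

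Thickness is subadditive in $\phi$. Hence no polytope has thickness $c(G,\phi)-1$ for all epimorphisms $\phi$, and \cite[Question~9.4]{FT15} has a negative answer if read literally. On the other hand, $(G,\alpha+\beta)$ splits over $\langle a,b\rangle\cong\Z^2$, so $c^{(2)}$ vanishes on all three classes.

\section{Proof of Theorem~\ref{thm:npi}}\label{sec:npi}

\subsection{Proof of the first statement}
Let $D=\DD(G)$. As homology commutes with directed unions, we may assume that $G$ is finitely generated. Choose cocycles $(G,f_1),\dots,(G,f_k)$ which span the dual of $D\otimes_{\Q G}I(G)$. By Theorem~\ref{thm:good} we can apply (G2) to each of them in turn. We obtain a subgroup $P$ which is elliptic for all the $f_i$, such that $H_2(P;D)\to H_2(G;D)$ is non-zero. We may take $P$ to be finitely generated.

Ellipticity says that each $f_i$ vanishes on $H_1(P;D)=\ker(D\otimes_{\Q P}I(P)\to D)$. So the map $H_1(P;D)\to H_1(G;D)$ is zero. By Theorem~\ref{thm:hull}, $P$ lies in a finitely generated subgroup $B$ with $\bb_1(B)=0$. The non-zero map on $H_2$ factors through $H_2(B;D)$, so $\bb_2(B)>0$. \qed

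\subsection{Proof of the second statement}
The group $\pi_1(X)$ is locally indicable by \cite{Wi22}. Suppose that its second $L^2$-Betti number is positive, and choose $B$ as in the first statement. Then $B\ne1$. Let $D=\DD(B)$, and let $X_B\to X$ be the cover corresponding to $B$. Choose a compact connected subcomplex $Y_0\subset X_B$ such that $\pi_1(Y_0)\to B$ is onto and $H_2(Y_0;D)\to H_2(B;D)$ is non-zero.

Since $H_1(B;D)=0$, the space $H_1(Y_0;D)$ is spanned by finitely many loops $\ell_j$ in the $1$-skeleton of $Y_0$ which are null-homotopic in $X_B$. In the fundamental group of the $1$-skeleton of $X_B$, write each $\ell_j$ as a product of conjugates of boundaries of $2$-cells. For each factor, attach to the base point of $Y_0$ a copy of the conjugating path with a copy of the $2$-cell at its end. The resulting complex maps combinatorially to $X_B$. We fold edges, and identify duplicated $2$-cells, until we have an immersion $Y\to X_B$ with $Y$ compact and connected.

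The map $\pi_1(Y_0)\to\pi_1(Y)$ is onto. It kills the $\ell_j$, because the immersion is $\pi_1$-injective on $1$-skeleta. Hence $H_1(Y;D)=0$. We have $H_2(Y;D)\ne0$ since $Y_0\to X_B$ factors through $Y$, and $H_0(Y;D)=0$ since $\pi_1(Y)$ maps onto $B\neq1$. Therefore $\chi(Y)>0$ and $\pi_1(Y)\neq1$. As $Y$ immerses in $X$, this is a contradiction. \qed

\section{Conclusion and questions}\label{sec:questions}

We have settled Problems~1 and~2 of \cite{JKS26} for virtually locally indicable groups, but not for arbitrary groups. Local indicability enters twice. It provides the skew field $D$, and it provides the epimorphism in Step~3 of the proof of Theorem~\ref{thm:good}. The strong Atiyah conjecture would replace the first use. We have no substitute for the second.

\begin{question}
Do Theorems~\ref{thm:main} and~\ref{thm:hull} hold for all torsion-free groups which satisfy the strong Atiyah conjecture?
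\end{question}

If $\ker\phi$ is non-trivial and locally free, then the edge group in Theorem~\ref{thm:main} is free, and we recover the formula $c(G,\phi)=\thk(\PP,\phi)+1$ in the form given in \cite{FT15}. By Section~\ref{sec:example}, this formula fails for some groups of deficiency one.

\begin{question}
For which groups as in Corollary~\ref{cor:marked} is $c^{(2)}(G,\phi)$ attained by a free edge group for every $\phi$?
\end{question}

\begin{thebibliography}{DHS04}
\bibitem[BNS87]{BNS87} R. Bieri, W. D. Neumann and R. Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987), 451--477.
\bibitem[BS78]{BS78} R. Bieri and R. Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. 53 (1978), 258--278.
\bibitem[DHS04]{DHS04} W. Dicks, D. Herbera and J. S\'anchez, \emph{On a theorem of Ian Hughes about division rings of fractions}, Comm. Algebra 32 (2004), 1127--1149.
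\bibitem[Fi24]{Fi24} S. P. Fisher, \emph{On the cohomological dimension of kernels of maps to $\Z$}, preprint (2024).
\bibitem[FLS26]{FLS26} S. P. Fisher, M. Linton and P. S\'anchez-Peralta, \emph{Coherent RFRS groups}, arXiv:2603.16763.
\bibitem[FLT19]{FLT19} S. Friedl, W. L\"uck and S. Tillmann, \emph{Groups and polytopes}, in: Breadth in contemporary topology, Proc. Sympos. Pure Math. 102, Amer. Math. Soc., 2019.
\bibitem[FT15]{FT15} S. Friedl and S. Tillmann, \emph{Two-generator one-relator groups and marked polytopes}, arXiv:1501.03489 (January 2015).
\bibitem[FK18]{FK18} F. Funke and D. Kielak, \emph{Alexander and Thurston norms, and the Bieri--Neumann--Strebel invariants for free-by-cyclic groups}, Geom. Topol. 22 (2018), 2647--2696.
\bibitem[Ga02]{Ga02} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002), 93--150.
\bibitem[HW16]{HW16} J. Helfer and D. T. Wise, \emph{Counting cycles in labeled graphs: the nonpositive immersion property for one-relator groups}, Int. Math. Res. Not. (2016), 2813--2827.
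\bibitem[HK20]{HK20} F. Henneke and D. Kielak, \emph{The agrarian polytope of two-generator one-relator groups}, J. Lond. Math. Soc. 102 (2020), 722--748.
\bibitem[Ho81]{Ho81} J. Howie, \emph{On pairs of $2$-complexes and systems of equations over groups}, J. Reine Angew. Math. 324 (1981), 165--174.
\bibitem[Hu70]{Hu70} I. Hughes, \emph{Division rings of fractions for group rings}, Comm. Pure Appl. Math. 23 (1970), 181--188.
\bibitem[Ja24]{Ja24} A. Jaikin-Zapirain, \emph{Free groups are $L^2$-subgroup rigid}, arXiv:2403.09515.
\bibitem[JKS26]{JKS26} A. Jaikin-Zapirain, M. Kudlinska and P. S\'anchez-Peralta, \emph{Thurston norm, polytopes and splitting complexity}, arXiv:2606.31774.
\bibitem[JL25]{JL25} A. Jaikin-Zapirain and M. Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. 201 (2025); arXiv:2303.05976.
\bibitem[JLA20]{JLA20} A. Jaikin-Zapirain and D. L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. 376 (2020), 1741--1793.
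\bibitem[Ki20]{Ki20} D. Kielak, \emph{The Bieri--Neumann--Strebel invariants via Newton polytopes}, Invent. Math. 219 (2020), 1009--1068.
\bibitem[KLL09]{KLL09} P. Kropholler, P. Linnell and W. L\"uck, \emph{Groups of small homological dimension and the Atiyah conjecture}, in: Geometric and cohomological methods in group theory, London Math. Soc. Lecture Note Ser. 358 (2009), 272--277.
\bibitem[LW17]{LW17} L. Louder and H. Wilton, \emph{Stackings and the $W$-cycles conjecture}, Canad. Math. Bull. 60 (2017), 604--612.
\bibitem[L\"u02]{Lu02} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
\bibitem[Ol26]{Ol26} B. Olmez, \emph{Thurston norm for graphs of free abelian groups and RAAGs}, arXiv:2612.08588.
\bibitem[Si87]{Si87} J.-C. Sikorav, \emph{Homologie de Novikov associ\'ee \`a une classe de cohomologie r\'eelle de degr\'e un}, Th\`ese, Orsay, 1987.
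\bibitem[Wi22]{Wi22} D. T. Wise, \emph{Coherence, local indicability and nonpositive immersions}, J. Inst. Math. Jussieu 21 (2022), 659--674.
\end{thebibliography}
\end{document}
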